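\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\def\pa{\partial}
\def\ve{\varepsilon}
\def\R{\mathbb R}
\def\bx{\mathbf x}
\def\bn{\mathbf n}
\def\bC{\mathbf C}
\def\bw{\mathbf w}
\def\bz{\mathbf z}
\def\fp{\mathfrak p}
\def\cP{\mathcal P}
\def\cE{\mathcal E}
\def\cH{\mathcal H}
\def\cK{\mathcal K}
\def\cD{\mathcal D}
\def\cG{\mathcal G}
\def\cA{\mathcal A}
\def\cN{\mathcal N}
\def\cR{\mathcal R}
\def\cX{\mathcal X}
\def\la{\langle}
\def\ra{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Scattering from infinity with boson stars]{Scattering from infinity for the Einstein-Klein-Gordon system with several boson stars}
\author{Claude}
\date{Autonomous unpublished manuscript}

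\begin{document}

\begin{abstract}
We construct solutions of the Einstein-Klein-Gordon system in $3+1$ dimensions, without symmetry, whose final state consists of any finite number of boson stars together with a dispersive Klein-Gordon wave. The stars have small masses and arbitrary distinct velocities, and the wave may be arbitrarily large. The spacetimes are smooth, asymptotically flat and future geodesically complete. The trajectories of the stars and the phase of the wave carry explicit logarithmic corrections. We first solve the equations to all orders at infinity in wave coordinates. We then remove the error by a backward estimate for the second variation of the Hamiltonian, which needs no decay for perturbations of a star.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The system}
We study the Einstein-Klein-Gordon system for a Lorentzian metric $g$ and a complex field $\phi$,
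\begin{equation}\label{EKG}
R_{\mu\nu}=\Re(\pa_\mu\phi\,\overline{\pa_\nu\phi})+\tfrac12 g_{\mu\nu}|\phi|^2,\qquad \Box_g\phi=\phi ,
\end{equation}
with stress tensor $T_{\mu\nu}=\Re(\pa_\mu\phi\,\overline{\pa_\nu\phi})-\frac12g_{\mu\nu}(\pa^\alpha\phi\,\overline{\pa_\alpha\phi}+|\phi|^2)$. We write $\bx=(t,x)$, and $\eta$ and $\Box$ for the Minkowski metric and its wave operator.

For a wave-Klein-Gordon model of \eqref{EKG}, Chen and Lindblad \cite{CL} found the asymptotics of small solutions and constructed solutions with prescribed small asymptotics. All matter disperses in that regime. The system \eqref{EKG} also has solitons, the boson stars, so a scattering theory for it must allow final states in which part of the matter stays bound. Constructing them is a form of the $N$-body problem of general relativity. The stars we use are the following. Let $Q>0$ be the radial ground state of
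\[
-\Delta Q+Q=U_QQ,\qquad U_Q=(-\Delta)^{-1}Q^2 .
\]

\begin{prop}[Boson stars]\label{stars}
For small $\ve>0$, the system \eqref{EKG} has a static spherically symmetric solution in wave coordinates $(\tau,y)$ of the form
\[
g=\eta+\ve^2\mathsf h_\ve(\ve y),\qquad \phi=\ve^2e^{i\omega\tau}f_\ve(\ve y),\qquad \omega=\sqrt{1-\ve^2},
\]
with $g_{0a}=0$, $f_\ve$ real and $|\pa^I\mathsf h_\ve(Y)|\le C_I\la Y\ra^{-1-|I|}$. As $\ve\to0$, $f_\ve\to Q$ in the Schwartz space and $(\mathsf h_\ve)_{\mu\nu}\to U_Q\delta_{\mu\nu}$ uniformly. Moreover $g_{\mu\nu}-\eta_{\mu\nu}-2m|y|^{-1}\delta_{\mu\nu}$ is a symbol of order $-2+\delta$ at infinity for all $\delta>0$, where $m/\ve\to\|Q\|_{L^2}^2/8\pi$.
\end{prop}

A set of \emph{scattering data} consists of distinct velocities $v_1,\dots,v_N$ in the open unit ball $\mathbb B$, parameters $\ve_j>0$, shifts $b_j\in\R^{1+3}$, and amplitudes $a_\pm\in C_c^\infty(\mathbb B\setminus\{v_1,\dots,v_N\})$. Let $u_j=(1-|v_j|^2)^{-1/2}(1,v_j)$, and let $(\tau_j,y_j)$ be linear Lorentz coordinates with $\pa_{\tau_j}=u_j$. We denote by $\Phi_j=(\eta+h_j,\phi_j)$ the star with parameter $\ve_j$ in these coordinates, and by $m_j$ and $\omega_j$ its mass and frequency.

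The data determine a gravitational field homogeneous of degree $-1$. Let $\rho=\sqrt{t^2-|x|^2}$, and let $Gf(t,x)=\frac1{4\pi}\int f(t+|x'|,x+x')|x'|^{-1}dx'$ be the advanced inverse of $-\Box$. Put
\begin{equation}\label{H}
\begin{gathered}
h_0=G\big[\rho^{-3}(|a_+|^2+|a_-|^2)(x/t)\,(\eta+2\,d\rho\otimes d\rho)\big],\\
H_j=\frac{2m_j}{|y_j|}(\eta+2\,d\tau_j\otimes d\tau_j),\qquad H=h_0+\sum_jH_j .
\end{gathered}
\end{equation}
This field modifies the phase of the wave. With $U(x/t)=\rho H(\pa_\rho,\pa_\rho)$, the wave is
\begin{equation}\label{phi0}
\phi_0=\phi_++\phi_-,\qquad \phi_\pm=\rho^{-3/2}e^{\pm i(\rho-\frac12U\ln\rho)}a_\pm(x/t).
\end{equation}
It also deflects the stars. If $\Gamma[\,\cdot\,]$ denotes the linearized Christoffel symbol, we set
\begin{equation}\label{cj}
c_j^\mu=\Gamma^\mu_{\alpha\beta}[H-H_j]\big|_{\bx=u_j}u_j^\alpha u_j^\beta,\qquad \bx_j=\bx-c_j\ln t-b_j,\qquad r=\min_j\la y_j(\bx_j)\ra .
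\end{equation}

\begin{theorem}[Scattering from infinity]\label{main}
Let $N\ge1$ and let $v_1,\dots,v_N\in\mathbb B$ be distinct. There is $\ve_0>0$, depending only on the velocities, with the following property. For every set of scattering data with these velocities and all $\ve_j\le\ve_0$, there are $T$ and a smooth solution of \eqref{EKG} in wave coordinates on $[T,\infty)\times\R^3$ such that, for all $I$ and all $\delta>0$,
\begin{equation}\label{asymp}
\begin{split}
\Big|\pa^I\Big(g-\eta-\sum_jh_j(\bx_j)-h_0\Big)\Big|&\le C_{I,\delta}\,(t+|x|)^{-1+\delta}r^{-1},\\
\Big|\pa^I\Big(\phi-\sum_j\phi_j(\bx_j)-\phi_0\Big)\Big|&\le C_{I,\delta}\,(t+|x|)^{-1+\delta}r^{-3/2}.
\end{split}
\end{equation}
The level sets of $t$ are Cauchy hypersurfaces, and all causal geodesics are future complete. For some $\bar v<1$,
\begin{equation}\label{norad}
\phi=0,\qquad |\pa^I(g-\eta)|\le C_I|x|^{-1-|I|}\qquad\text{when }|x|\ge\bar vt .
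\end{equation}
\end{theorem}

There is no smallness condition on $a_\pm$ or on the velocities. The shift $b_j$ prescribes both the position and the phase of the star. When $a_\pm=0$, formula \eqref{cj} reads
\[
c_j=\sum_{k\ne j}m_k\,\frac{u_j+\gamma_{jk}(2\gamma_{jk}^2-3)u_k}{(\gamma_{jk}^2-1)^{3/2}},\qquad \gamma_{jk}=-\eta(u_j,u_k),
\]
which is the correction computed formally for point masses, see \cite{SS}. By \eqref{norad} the spacetime is asymptotically flat and has no outgoing gravitational radiation. Reversing time gives $N$ stars that come in from infinity with no incoming radiation. We do not prescribe a nontrivial gravitational radiation field, and we make no claim about uniqueness or about $t<T$.

\vspace{1ex}
The stability of Minkowski space with a massive field is due to LeFloch-Ma \cite{LM}, Wang \cite{Wa} and Ionescu-Pausader \cite{IP}; see \cite{MWZ} for recent asymptotics. Scattering from infinity was studied for wave equations by Lindblad-Schlue \cite{LS}, for wave-Klein-Gordon models in \cite{CL,Ou}, and for related massive systems in \cite{Ch,Bo}. Boson stars were found in \cite{Ka,RB}, and their existence was proved by Bizo\'n-Wasserman \cite{BW}. We include a proof of Proposition \ref{stars} because we need the linearized operator.

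Multi-solitons with a Coulomb interaction were constructed for the Newtonian limit of \eqref{EKG} by Krieger-Martel-Rapha\"el \cite{KMR} and Wu \cite{Wu}, and for the energy critical wave equation by Kadar \cite{Kad}. For Einstein's equations, a small soliton or black hole has been followed for finite rescaled times \cite{St,Ya,Hi}, and spacetimes converging to one black hole were constructed in \cite{DHR}. Angelopoulos-Kadar \cite{AK} solve a scalar model of the problem with several black holes. To our knowledge, no solution of \eqref{EKG} converging to two or more receding stars, or to a star and a nontrivial wave, was known.

\subsection{Heuristics for the approximate solution}
As in \cite{Hi,Kad,AK}, we alternate between a stationary problem near each star and a flat wave equation at distances comparable to $t$. We always solve the latter with $G$, which preserves symbols on $\{t\ge0\}$. Thus no singularity appears along the light cone, and the wave coordinate condition follows from a Liouville argument.

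The stationary operator of a star has a cokernel, which comes from translations and the phase. It is odd under $(\tau,y,\phi)\mapsto(-\tau,-y,\bar\phi)$. The field of the other bodies is even up to a relative error $O(|y|/t)$. Hence an error of size $t^{-k}$ has an obstruction of size only $t^{-k-1}$. Changing the velocity of the star by $O(t^{-k})$ removes it, and the iteration closes.

\subsection{Energy estimates}
Once the error decays faster than any power, a polynomial bound for the linearized flow suffices, even with a loss of derivatives. We cannot count on local decay, since the Coulomb potential of a star has infinitely many bound states. Following Martel-Merle \cite{MM}, we use an energy associated with a vector field that is tangent to every star and Killing up to $O(1/t)$. For Einstein's equations this is the second variation of the Hamiltonian, or canonical energy \cite{HW}. It does not control the gauge waves that an oscillating star emits in wave coordinates. We therefore put only the linearized solution in the elliptic gauge of \cite{ADM}, prove coercivity there, and recover the gauge transformation afterwards.

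The wave $\phi_0$ causes a further difficulty. A metric perturbation of unit energy produces a Klein-Gordon source of size $t^{-1/2}$ in $L^2$, while we can afford only $t^{-1}$. In \cite{CL} the two fields are given different weights in time, but inside a star they have to be estimated together. Instead we absorb the frequencies below $t^{-1/2}$ in a variation of the phase of $\phi_0$. The remaining frequencies, and the error made by this variation, both contribute exactly $O(t^{-1})$.

\section{Notations}

\subsection{Wave coordinates}
For $\Phi=(g,\phi)$ let $W^\mu=-\Box_gx^\mu$, $W_\mu=g_{\mu\nu}W^\nu$ and
\[
\cE(\Phi)=\big(-2R_{\mu\nu}+2\Re(\pa_\mu\phi\,\overline{\pa_\nu\phi})+g_{\mu\nu}|\phi|^2,\ \Box_g\phi-\phi\big),\qquad
\cP(\Phi)=\cE(\Phi)+(\pa_\mu W_\nu+\pa_\nu W_\mu,\,0).
\]
The reduced operator $\cP=(\cP^1,\cP^2)$ is covariant under affine maps, and
\[
\cP^1_{\mu\nu}=g^{\alpha\beta}\pa_\alpha\pa_\beta g_{\mu\nu}+F_{\mu\nu}(g)(\pa g,\pa g)+2\Re(\pa_\mu\phi\,\overline{\pa_\nu\phi})+g_{\mu\nu}|\phi|^2 .
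\]
The operator $\Box_g$ always acts on components as scalars. Writing $\pa_\alpha W_\beta=\nabla_\alpha(W_\mu)\nabla_\beta(x^\mu)$ in the Bianchi identity gives
\begin{equation}\label{bianchi}
\Box_gW_\beta-W^\mu\pa_\beta W_\mu=\nabla^\alpha\big(\cP^1_{\alpha\beta}-\tfrac12g_{\alpha\beta}\operatorname{tr}_g\cP^1\big)-2\Re(\cP^2\,\overline{\pa_\beta\phi}).
\end{equation}
The variations in the direction $\mathcal L_\xi\Phi$ are
\begin{equation}\label{gaugevar}
D\cE(\Phi)\mathcal L_\xi\Phi=\mathcal L_\xi\cE(\Phi),\qquad \delta W^\mu=\Box_g\xi^\mu+\xi(W^\mu).
\end{equation}

\subsection{Weights and vector fields}
Let $s=t+\frac12(t^2+|x|^2)^{1/2}$. On $\{t\ge0\}$ it is comparable to $t+|x|$, and its gradient is uniformly timelike. Let $\cK_0$ be the cone over the supports of $a_\pm$. Fix $\kappa>0$ so that $\cK_0$ and the cones $\cK_j=\{|y_j|\le7\kappa\tau_j\}$ are disjoint and lie strictly inside the light cone. Let $0\le\chi\le1$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put $\chi_j=\chi(|y_j|/3\kappa\tau_j)$ and $\tilde\chi_j=\chi(|y_j|/\kappa\tau_j)$, extended by zero outside $\cK_j$, and
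\[
V=\sum_j\chi_jv_j,\qquad \Theta=\sum_j\chi_j\,\omega_j\sqrt{1-|v_j|^2},\qquad X=\pa_t+V\cdot\nabla .
\]
Then $\sup(|V|^2+\Theta^2)<1$. We write $\hat y_j=y_j(\bx_j)$ and $\bw=\sum_j\bw_j$, where $\bw_j=\ve_j\la\ve_j\hat y_j\ra^{-2}$.

Constants may depend on the scattering data, but never on $T$. A \emph{uniform} constant depends only on the velocities. We write $o(1)$ for a quantity that is made arbitrarily small by first choosing $\ve_0$ small, depending only on the velocities, and then $T$ large.

\subsection{Symbols}
Symbols are defined for $t\ge0$ and large $s$. With $r_0=\min_j\la y_j\ra$, we say that $f\in S^{k,l}$ if
\[
|\pa^IX^nf|\lesssim s^{-k-n+\delta}r_0^{-l-|I|}\qquad\text{for all }I,\ n\text{ and }\delta>0 .
\]
For $t\ge2$ the ratio of $r$ and $r_0$, and its inverse, are $O(\ln s)$. We have $S^{k+1,l-1}\subset S^{k,l}$. We write $S^k$ for functions of $\tau$ with $|\pa_\tau^nf|\lesssim\tau^{-k-n+\delta}$.

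On $\cK_j$ let $f^\dagger(\tau_j,y_j)=\overline{f(\tau_j,-y_j)}$. Even and odd refer to $\dagger$, applied to metric components and to the envelope $\varphi$ of a field $e^{i\omega_j\tau_j}\varphi$. Put
\[
S^{k,l}_\pm=\{f\in S^{k,l}:\ f\mp f^\dagger\in S^{k+1,l-1}\text{ on }\cK_1,\dots,\cK_N\}.
\]
In a product the orders add and the signs multiply. Multiplication by $i$ changes the sign, and $\pa:S_\pm^{k,l}\to S_\mp^{k,l+1}$. If $f\in S^{k,0}$ is real and $\pa f\in S^{k+1,0}$, then $f\in S_+^{k,0}$.

\begin{lemma}\label{green}
Let $k>0$ and $l\in\{0,1\}$. Then $G:S^{k,l+2}\to S^{k,l}$, and $G(-\Box f)=f$ for $f\in S^{k,0}$.
\end{lemma}

\begin{proof}
By a partition of unity we may assume that $|\pa_\tau^n\pa_y^If|\lesssim s^{-k-n+\delta}\la y\ra^{-l-2-|I|}$ in one of the rest frames. There
\[
Gf(\tau,y)=\frac1{4\pi}\int\frac{f(\tau+|y-y'|,y')}{|y-y'|}\,dy',
\]
and the value of $s$ at the point of integration is $\gtrsim s+|y-y'|$. Derivatives in $\tau$ commute with $G$. For $y$ near $y_0$, split $f$ smoothly at $|y'-y_0|\sim\la y_0\ra/4$. In the near part we let the $y$ derivatives fall on $f$, which gives the bound at once. In the far part we let them fall on $|y-y'|$. Each gains a factor $\la y_0\ra^{-1}$, and
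\[
\int(s+|y'|)^{-k+\delta}(\la y_0\ra+|y'|)^{-1}\la y'\ra^{-l-2}dy'\lesssim s^{-k+2\delta}\la y_0\ra^{-l}.
\]
The identity holds for $\chi(s/R)f$. At a fixed point the commutator contributes $O(R^{-k+\delta})$, and we let $R\to\infty$.
\end{proof}

\section{A single boson star}

We use known facts about
\[
L_-=-\Delta+1-U_Q,\qquad L_+=L_--2Q(-\Delta)^{-1}(Q\,\cdot\,).
\]
The function $Q$ minimizes the Hartree energy at fixed mass \cite{Li}. Hence $L_-\ge0$ with kernel $\R Q$, and $L_+\ge0$ on $Q^\perp$. The kernel of $L_+$ is spanned by the $\pa_aQ$ \cite{Le}. Scaling gives $L_+(2Q+Y\cdot\nabla Q)=-2Q$, so $\la L_+^{-1}Q,Q\ra=-\frac14\|Q\|_{L^2}^2\neq0$. It follows in the usual way that for $f=f_1+if_2$
\begin{equation}\label{coerc0}
\la L_+f_1,f_1\ra+\la L_-f_2,f_2\ra\ge c\|f\|_{H^1}^2-C\big(\la f_1,Q\ra^2+\la f_2,Q\ra^2+|\la f_1,\nabla Q\ra|^2\big).
\end{equation}

Let $C^n_b$ be the weighted $C^{n,1/2}$ space of functions decaying like $\la Y\ra^{-b}$. The map $\Delta:C^2_b\to C^0_{b+2}$ is an isomorphism for $0<b<1$, and is onto for nonintegral $b<1$. The same holds for $g^{ab}\pa_a\pa_b$ if $g$ is asymptotically Euclidean; see \cite{Ba} for the weighted theory. For $-1<b<0$ the kernel of $\Delta$ consists of the constants, so $\Delta$ is an isomorphism on odd functions. We put $\mathcal Y_b^n=C_b^n\times\la Y\ra^{-10}C^{n,1/2}$.

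\begin{proof}[Proof of Proposition \ref{stars}]
Insert $g=\eta+\ve^2\mathsf h$ and $\phi=\ve^2e^{i\omega\tau}f$, where $\mathsf h,f$ are functions of $(\tau',Y)=(\ve^2\tau,\ve y)$. Then $\ve^{-4}\cP$ is smooth in $\ve$, and at $\ve=0$ it equals
\begin{equation}\label{newton}
\big(\Delta\mathsf h_{\mu\nu}+\delta_{\mu\nu}|f|^2,\ -2i\pa_{\tau'}f+\Delta f-f+\mathsf h_{00}f\big).
\end{equation}
This vanishes at $(U_Q\delta_{\mu\nu},Q)$. The stationary linearization there is a compact perturbation of $(\Delta,\Delta-1)$, and eliminating $\mathsf h$ turns it into $-L_+\Re f-iL_-\Im f$. Its kernel is odd. Hence it is an isomorphism between the even parts of $\mathcal Y^2_{1/2}$ and $\mathcal Y^0_{5/2}$, and the implicit function theorem gives a solution of $\cP=0$. By uniqueness this solution is invariant under $O(3)$, and under time reversal with complex conjugation.

Schauder estimates, and iteration of the two equations, give the Schwartz bounds for $f$ and $\Delta\mathsf h=O(\la Y\ra^{-4+\delta})$, uniformly in $\ve$. Thus $\mathsf h$ is a constant matrix times $|Y|^{-1}$, up to a symbol of order $-2+\delta$. By \eqref{bianchi}, $W$ lies in the kernel of an $O(\ve^2)$ perturbation of $\Delta$ on $C^2_{1/2}$, so $W=0$. This and the symmetry force the matrix to be a multiple of $\delta_{\mu\nu}$. Its limit is read off from $U_Q$.
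\end{proof}

Write the linearization of $\cP$ at the star, acting on metric components and envelopes, as
\[
L=L_0+L_1\pa_\tau+L_2\pa_\tau^2 .
\]
The operators $L_0$ and $L_2$ preserve parity, and $L_1$ reverses it. Let $\cX^l$ be the Fr\'echet space of pairs $(h,\varphi)$ on $\R^3$ with $\varphi$ Schwartz and $h$ a symbol of order $-l+\delta$ for all $\delta>0$. Then $L_n:\cX^l\to\cX^{l+2-n}$. The derivatives $Z_\mu\in\cX^2$ of the star in the four coordinate directions are odd, and $L_0Z_\mu=0$.

\begin{lemma}\label{inner}
For small $\ve$, the map $L_0:\cX^1_{\rm even}\to\cX^3_{\rm even}$ is an isomorphism. Let $B_\mu=-L_0^{-1}L_1Z_\mu$ and $K_\mu=L_2Z_\mu+L_1B_\mu$, so that for $z=z(\tau)\in\R^{1+3}$
\begin{equation}\label{modes}
L(z\cdot Z+\dot z\cdot B)=\ddot z\cdot K+\dddot z\cdot L_2B .
\end{equation}
Then $(w,\lambda)\mapsto L_0w+\lambda\cdot K$, from $\cX^0_{\rm odd}\times\R^4$ to $\cX^2_{\rm odd}$, has a continuous right inverse.
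\end{lemma}

\begin{proof}
We use the rescaled variables, and normalize the $Z_\mu$ so that their scalar parts tend to $iQ$ and $\pa_aQ$. We have seen that $L_0$ is invertible on the even part of $\mathcal Y^2_{1/2}$. At $\ve=0$, \eqref{newton} shows that the scalar parts of $B_0$ and $B_a$ are $2L_+^{-1}Q$ and $iY_aQ$, and that
\[
K_0=(0,-4iL_+^{-1}Q),\qquad K_a=(0,2Y_aQ).
\]
These pair nondegenerately with $iQ$ and $\pa_aQ$, which span the cokernel. So at $\ve=0$ the second map sends the odd part of $\mathcal Y^2_{-1/2}$, times $\R^4$, onto the odd part of $\mathcal Y^0_{3/2}$. Surjectivity persists for small $\ve$, and the kernel has finite dimension. Since $L_0-(\Delta,\Delta-1)$ gains a power of $\la Y\ra^{-1}$, elliptic regularity and the mapping properties of $\Delta$ put the solutions in $\cX^1$ and $\cX^0$ respectively.
\end{proof}

\section{The approximate solution}

\begin{prop}\label{approx}
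There is a smooth $\Phi=(g,\phi)$ on $\{t\ge T\}$ which satisfies \eqref{asymp} and \eqref{norad}, and for which $\cP(\Phi)$, $W$ and $\cE(\Phi)$ are $O(s^{-\infty})$ with all derivatives. We have $\phi=\sum_{j=0}^N\phi^{(j)}$, with $\phi^{(0)}$ supported in $\cK_0$ and the other $\phi^{(j)}$ in $\{|y_j|\le\frac52\kappa\tau_j\}$. For $j\ge1$,
\begin{equation}\label{bounds}
\begin{gathered}
|\pa^I(g-\eta)|+s|\pa^IXg|\lesssim r^{-1-|I|},\qquad |\pa^I(X-i\Theta)\phi^{(j)}|\lesssim s^{-1}r^{-\infty},\\
|\pa^I(\phi^{(j)}-\phi_j(\bx_j))|\lesssim s^{-1+\delta}r^{-\infty},
\end{gathered}
\end{equation}
except that on $\cK_0$ the derivatives of $g$ of order three or more are only $O(s^{-3})$. Finally,
\begin{equation}\label{small}
|g-\eta|\le o(1)\sum_j\la\ve_j\hat y_j\ra^{-1}+Cs^{-1},\qquad |\pa g|+\sum_{j\ge1}|\pa^{\le1}\phi^{(j)}|\le o(1)\bw+Cs^{-2}.
\end{equation}
\end{prop}

\subsection{The iteration scheme}
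To move the stars, we take $\R^{1+3}$-valued functions $z_j\in S^0$ and put
\[
\Psi(\bx)=\bx+\sum_j\chi_jz_j(\tau_j),\qquad \cP_z(\Phi)=\cP(\Phi\circ\Psi^{-1})\circ\Psi ,
\]
where the composition is componentwise. Thus $\cP_z$ is $\cP$ with each $\pa_\alpha$ changed by a vector field with coefficients in $S^{1,0}$. Where $\chi_j=1$, the only change is that $\pa_\tau$ becomes $(1+\dot z_j^0)^{-1}(\pa_\tau-\dot z_j^a\pa_a)$.

To describe the oscillations we use two scales, as in \cite{CB}. On $\cK_0$ we let symbols depend smoothly on $\theta\in\R/2\pi\mathbb Z$, and we replace $\pa_\alpha$ by $\pa_\alpha+\pa_\alpha\rho\,\pa_\theta$. At the end we set $\theta=\rho$. The mean in $\theta$ is denoted by $f_{\rm av}$, and $f_{\rm osc}=f-f_{\rm av}$ is always supported in $\cK_0$. We regard $\phi_\pm$ as a multiple of $e^{\pm i\theta}$.

All scalar fields below have the form $\sum_{j\ge1}e^{i\omega_j\tau_j}\varphi_j+\varphi_0$, with $\varphi_j$ supported in $\operatorname{supp}\tilde\chi_j$ and $\varphi_0$ in $\cK_0$. A pair with metric part $h$ is called
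\begin{itemize}
\item an \emph{error of order $k$} if $h\in S_+^{k,3}$, $\varphi_j\in S_+^{k,\infty}$ and $\varphi_0\in S^{k+5/2,0}$;
\item an \emph{outer error of order $k$} if $h\in S^{k+2,1}$, $\varphi_j=0$ and $\varphi_0\in S^{k+5/2,0}$;
\item a \emph{correction of order $k$} if $h_{\rm av}\in S_+^{k,1}$, $h_{\rm osc}\in S^{k+3,0}$, $\varphi_j\in S_+^{k,\infty}$ and $\varphi_0\in S^{k+3/2,0}$.
\end{itemize}

The leading source produced by $\phi_0$ is $\Sigma=2|\pa_\theta\phi_0|^2d\rho\otimes d\rho+|\phi_0|^2\eta$, and $h_0=G\Sigma_{\rm av}$. We start from $z=0$ and
\[
\Phi^0=\Big(\eta+\sum_{j\ge1}h_j+h_0+\pa_\theta^{-2}\Sigma_{\rm osc},\ \sum_{j\ge1}\tilde\chi_j\phi_j+\phi_0\Big).
\]
On $\cK_0$, modulo operators that gain two powers of $s$,
\begin{equation}\label{WKB}
\Box_g-1=-(\pa_\theta^2+1)-2\Big(\pa_\rho+\frac3{2\rho}\Big)\pa_\theta-\frac U\rho\,\pa_\theta^2 ,
\end{equation}
and the right side annihilates $\phi_0$. On $\cK_j$ the external field $h^{\rm ext}=h_0+\sum_{i\ne j,\,i\ge1}h_i$ lies in $S^{1,0}_+$. It differs from $H-H_j$ by an element of $S_+^{2,0}$, and $\cP(\eta+h^{\rm ext},0)\in S^{4,0}$. Every term of $\cP$ contains an even number of derivatives. It follows that $\cP(\Phi^0)$ is an error of order $1$, and that on $\{\tilde\chi_j=1\}$
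\begin{equation}\label{first}
\cP(\Phi^0)\equiv(L-\Box)(H-H_j).
\end{equation}
Here $L$ is the operator of the $j$th star. At stage $k$, the sign $\equiv$ means equality modulo errors of order $k+1$ and outer errors of order $k$.

Suppose now that $\Phi-\Phi^0$ is a correction of order $1$, that $z_j\in S^0$, and that $e=\cP_z(\Phi)$ is an error of order $k$. We will make it an error of order $k+1$ by adding a correction $w$ of order $k$ to $\Phi$, and functions $z_j'\in S^{k-1}$ to the $z_j$.

\subsection{Corrections near the stars}
On $\{\tilde\chi_j=1\}$ we have
\begin{equation}\label{change}
\cP_{z+z'}(\Phi+w)-\cP_z(\Phi)\equiv L(w-z_j'\cdot Z).
\end{equation}
Indeed, every other term contains a factor coming from $w$ or $\dot z'$, and a second factor coming from $\Phi-\Phi_j$, $\dot z$, $w$ or $\dot z'$, all of which lie in $S_+^{1,0}$. By the product rules such a term is an error of order $k+1$. The only exceptions are the terms in which $\dot z'$ or $\ddot z'$ multiplies derivatives of $h^{\rm ext}$ alone, and these lie in $S^{k+3,0}\subset S^{k+2,1}$. Where $r_0\sim s$, all contributions of this step, including those of cutoffs, are $\equiv0$. So it suffices to cancel $e$ by the right side of \eqref{change}, and then to multiply $w$ by $\tilde\chi_j$.

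\subsubsection{The case $k\ge2$}
Split $\chi_je=e_++e_-$ into its even and odd parts. As functions of $\tau$, they are symbols of class $S^k$ with values in $\cX^3$, and of class $S^{k+1}$ with values in $\cX^2$. By Lemma \ref{inner} we can solve
\[
L_0w_+=-e_+,\qquad L_0w_-+\lambda\cdot K=-e_--L_1\pa_\tau w_+ .
\]
Solve $\ddot z_j'=-\lambda\in S^{k+1}$ by integrating twice from infinity, and put $w=w_++w_--\dot z_j'\cdot B$. By \eqref{modes}, the remaining error is
\[
L_1\pa_\tau w_-+L_2\pa_\tau^2(w_++w_-)+\dot\lambda\cdot L_2B .
\]
Its metric part lies in $S^{k+2,1}$ and its scalar part in $S^{k+2,\infty}$, so it is $\equiv0$.

\subsubsection{The case $k=1$}
This step is explicit and produces \eqref{cj}. Let $\Gamma^\mu_{\alpha\beta}(\tau)$ be the value of $\Gamma^\mu_{\alpha\beta}[H-H_j]$ at $(\tau,0)$ in the rest frame. It is a multiple of $\tau^{-2}$. Put
\[
z_j'=c_j\ln(u_j^0\tau)+b_j,\qquad \xi_0^\mu=-z_j'^\mu-\tau\Gamma^\mu_{0a}y^a+\tfrac12\Gamma^\mu_{ab}y^ay^b ,
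\]
where $u_j^0=(1-|v_j|^2)^{-1/2}$. Then $\pa_\alpha\pa_\beta\xi_0^\mu=\Gamma^\mu_{\alpha\beta}$ on $y=0$. So the gradient of $H-H_j-\mathcal L_{\xi_0}\eta$ vanishes on that line. Being homogeneous of degree $-1$, this tensor vanishes there too, and it lies in $S^{3,-2}$. The trace reversed sources of the fields \eqref{H} are divergence free. Hence $\eta^{\alpha\beta}\Gamma^\mu_{\alpha\beta}=0$ and $\Box\xi_0\in S^{3,-1}$.

Let $g_j=\eta+h_j$. Choose $\xi_1$, equal to $\tau^{-2}$ times a symbol in $y$ of order $1+\delta$ for all $\delta>0$, with
\[
g_j^{ab}\pa_a\pa_b\xi_1^\mu=-(g_j^{\alpha\beta}-\eta^{\alpha\beta})\Gamma^\mu_{\alpha\beta}.
\]
For $\xi=\xi_0+\xi_1$ we then have $(g_j)_{\mu\nu}\Box_{g_j}\xi^\nu-\eta_{\mu\nu}\Box\xi_0^\nu\in S^{3,0}$. Put
\[
w=\mathcal L_\xi\Phi_j-\mathcal L_{\xi_0}\eta+z_j'\cdot Z .
\]
This is a correction of order $1$, because $\xi_0+z_j'\in S_-^{1,-1}$, $\pa\xi_0\in S_+^{1,0}$ and $\xi_1\in S^{2,-1}$. By \eqref{first} and \eqref{change}, the new error is
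\[
(L-\Box)(H-H_j-\mathcal L_{\xi_0}\eta)+\big(L\mathcal L_\xi\Phi_j-\Box\mathcal L_{\xi_0}\eta\big).
\]
Both terms have metric part in $S^{3,1}$, the second by \eqref{gaugevar}, and the scalar part lies in $S^{3,\infty}$. So the error is $\equiv0$.

\subsection{Corrections away from the stars}
It remains to remove an outer error $(e^1,e^2)$ of order $k$, modulo errors of order $k+1$. We do so in four steps.

First we remove the harmonics $e^{\pm i\theta}$ of $e^2$. By \eqref{WKB} this is a transport equation in $\rho$ with integrating factor $\rho^{3/2\pm iU/2}$. Integrating from infinity gives a correction in $S^{k+3/2,0}$. It changes $e^1$ by an element of $S^{k+3,0}$, which is allowed in an outer error.

Second, we add $h=Ge^1_{\rm av}$ to the metric. Lemma \ref{green} gives $h\in S^{k+1,0}$ and $\pa h\in S^{k+2,0}$, so $h\in S_+^{k+1,0}$. Since $g-\eta\in S_+^{0,1}$, the error changes by $(-e^1_{\rm av},\,h(\pa_\rho,\pa_\rho)\phi_0)$ modulo order $k+1$.

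Third, we add $\vartheta\,\pa_\theta\phi_0$ to $\phi$, where $\vartheta\in S^{k,0}$ solves $2\pa_\rho\vartheta=-h(\pa_\rho,\pa_\rho)$ near $\cK_0$. This cancels the new scalar error. It changes $e^1$ by $\vartheta\,\pa_\theta\Sigma$, which has mean zero.

Now $e^1$ has mean zero and $e^2$ has no harmonics $e^{\pm i\theta}$. We remove both by adding $(\pa_\theta^{-2}e^1,(\pa_\theta^2+1)^{-1}e^2)$. This completes the induction. Borel summation gives $\Phi$ and $z_j$ with $\cP_z(\Phi)\in S^{\infty,0}$, where $\Phi-\Phi^0$ is a correction of order $1$ and
\begin{equation}\label{zj}
z_j-c_j\ln(u_j^0\tau)-b_j\in S^1 .
\end{equation}

\subsection{The wave coordinate condition}
Let $W$ be the gauge vector of $\Phi\circ\Psi^{-1}$, composed with $\Psi$. Each star is in wave coordinates, so $W\in S^{1,1}$. Suppose that $W\in S^{k,1}$ with $k\ge1$. By \eqref{bianchi}, $g_j^{ab}\pa_a\pa_b(\chi_jW)\in S^{k+1,2}$. Inverting this operator on $C^2_b$ with $b>0$ arbitrarily small gives $\chi_jW\in S^{k+1,0}$. Hence $W\in S^{k+1,0}$.

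On $\cK_0$, the oscillating part of \eqref{bianchi} expresses $\pa_\theta^2W_{\rm osc}$ through $W_{\rm osc}$ with a gain of $s^{-1}$, modulo $S^{k+4,0}$. So $W_{\rm osc}\in S^{k+4,0}$. The mean of \eqref{bianchi} now gives $\Box W_{\rm av}\in S^{k+1,3}$, and Lemma \ref{green} yields $W\in S^{k+1,1}$. By induction $W=O(s^{-\infty})$.

Finally we set $\theta=\rho$ and rename $\Phi\circ\Psi^{-1}$ as $\Phi$. Where $\chi_j=1$ we have $u_j^0\tau_j=t+O(|y_j|)$, so \eqref{zj} gives $\Psi^{-1}(\bx)-\bx_j\in S^{1,-1}$ there. Also $\dot z_j=O(\tau^{-1})$, with no loss. The stated bounds hold for the explicit terms $h_j\circ\Psi^{-1}$, $\phi_j\circ\Psi^{-1}$, $h_0$ and $\pa_\theta^{-2}\Sigma_{\rm osc}$, by Proposition \ref{stars} and their definitions. The correction of order $1$ is smaller by a factor $s^{-1+\delta}$. This proves Proposition \ref{approx}.

\section{The linearized system}

From now on $\Phi$ is the approximate solution. For $t_0\ge T$ let
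\[
\|f\|_{k,m}=\sum_{|I|\le k}\|s^m\pa^If\|_{L^2(\{t\ge t_0\})}.
\]
All estimates are uniform in $t_0$. The Sobolev, trace and interpolation inequalities hold for these norms, as one sees by summing over unit cubes. The goal of this section is the following.

\begin{prop}\label{linear}
Let $M$ be large and $T\ge T(M)$. If $w=(h,\psi)$ is smooth on $\{t\ge t_0\}$ and vanishes for large $s$, then
\[
\|w\|_{0,9M/8}\le C_M\big(\|w\|_{3,M}+\|D\cP(\Phi)w\|_{1,2M}\big).
\]
\end{prop}

We start with the scalar equation.

\begin{lemma}\label{scalar}
Let $\mu\in\{0,1\}$ and let $m$ be large. If $f$ vanishes for large $s$, then
\[
\sup_{t\ge t_0}\|s^{m-2}\pa^{\le1}f(t)\|_{L^2}+\|\pa f\|_{0,m-1}+\|f\|_{0,m-2}\lesssim\|(\Box_g-\mu)f\|_{0,m}.
\]
Solutions of $\Box_gf=0$ satisfy $\|\pa f(t)\|_{L^2}\lesssim(t/t_1)^C\|\pa f(t_1)\|_{L^2}$ for $t\ge t_1\ge T$.
\end{lemma}

\begin{proof}
The field $X$ is uniformly timelike and $\mathcal L_Xg=O(1/s)$, which gives the second claim. For the first, use the multiplier $s^{2m-1}X$. The derivative of the weight contributes at least $cms^{2m-2}(|\pa f|^2+\mu|f|^2)$ with the sign of the energy, and this absorbs the deformation tensor. Hardy's inequality in $t$ controls $f$.
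\end{proof}

\subsection{The Hamiltonian}
We recall the formulation of \cite{ADM}. Let $\bn=(\bn^0,\bn^i)$ be the lapse and shift of the level sets of $t$. Let $P=(q,\phi,\pi,p)$ consist of the induced metric, the field and their momenta, so that $p=2\sqrt q\,(\pa_t\phi-\bn^i\pa_i\phi)/\bn^0$. The constraint map is
\[
\begin{split}
\bC_0&=q^{-1/2}\big(|\pi|_q^2-\tfrac12(\operatorname{tr}_q\pi)^2+\tfrac14|p|^2\big)+q^{1/2}\big(-R(q)+|\nabla\phi|_q^2+|\phi|^2\big),\\
\bC_i&=-2q_{ij}\nabla_k\pi^{jk}+\Re(\bar p\,\pa_i\phi).
\end{split}
\]
Primes on functionals denote derivatives in $P$, and $J$ is the standard symplectic matrix. For any $\Phi$, the quantities $\bC(P)$ and $\pa_tP-J\bC'(P)^*\bn$ are linear combinations of the components of $\cE(\Phi)$, with coefficients smooth in $g$. The $q$ and $\phi$ components of the latter vanish. We also use Dirac's identity \cite{Di}, valid for every $P$:
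\begin{equation}\label{dirac}
\la\nu,\bC'J\bC'^*\bn\ra=\la[\nu,\bn],\bC\ra,
\end{equation}
where $[\nu,\bn]^0=\nu^i\pa_i\bn^0-\bn^i\pa_i\nu^0$ and $[\nu,\bn]^i=q^{ij}(\nu^0\pa_j\bn^0-\bn^0\pa_j\nu^0)+\nu^j\pa_j\bn^i-\bn^j\pa_j\nu^i$.

Put $\bn_X=\bn+(0,V)$ and
\[
\cH=\int\bn_X\cdot\bC-\Theta\Re(\bar p\,i\phi)\,dx,\qquad \cD=\pa_t+\mathcal L_V-i\Theta,
\]
where $\Theta$ acts only on $\phi$ and $p$. The evolution equations take the form $\cD P=J\cH'$. We integrate the second derivatives of $q$ by parts and drop the boundary term. The density of $\cH$ is then a phase invariant quadratic form in
\[
\Xi=(\nabla q,\nabla\bn_X,\pi,\phi,\nabla\phi,p),
\]
with coefficients smooth in $(q,\bn_X,\Theta)$.

Unless stated otherwise, we evaluate everything at $\Phi^\circ=(g,\phi-\phi^{(0)})$, the approximate solution with the wave removed. Note that $\cE(\Phi^\circ)=O(s^{-3})$. By \eqref{bounds},
\begin{equation}\label{slow}
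|X(q,\bn_X,\Theta)|\lesssim s^{-1},\qquad |\Xi|+s|(X-i\Theta)\Xi|\lesssim r^{-1}.
\end{equation}
Variations of $P$ and $\bn$ are denoted by $\zeta=(\gamma,\psi,\varpi,\fp)$ and $\nu$. We use the norms $\|\zeta\|$ of $\dot H^1\times H^1\times L^2\times L^2$ and $\|\zeta\|_-$ of $L^2\times L^2\times\dot H^{-1}\times H^{-1}$. They are dual under the form $\Omega(\zeta_1,\zeta_2)=\la J^{-1}\zeta_1,\zeta_2\ra$. Hardy's inequality $\|f/r\|_{L^2}\lesssim\|\nabla f\|_{L^2}$ gives
\begin{equation}\label{bounded}
\|J\cH''\zeta\|_-+\|(\cD-\pa_t)\zeta\|_-\lesssim\|\zeta\|,\qquad \|J\bC'^*\nu\|_-\lesssim\|\nabla\nu\|_{L^2}.
\end{equation}
Our energy is $E(\zeta)=\frac12\la\cH''\zeta,\zeta\ra$.

\begin{lemma}\label{identities}
We have
\[
\Big|\frac{d}{dt}E(\zeta)-\la\cH''\zeta,\cD\zeta\ra\Big|\lesssim t^{-1}\|\zeta\|^2,\qquad
|\la\cH''\zeta,J\bC'^*\nu\ra|\lesssim\big(t^{-1}\|\zeta\|+\|\bC'\zeta\|_{L^2}\big)\|\nabla\nu\|_{L^2}.
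\]
\end{lemma}

\begin{proof}
Apply $X$ to the density of $E$. By phase invariance we may use $X-i\Theta$ on the scalar factors. Derivatives of the background gain $t^{-1}$ by \eqref{slow}. So do the terms with derivatives of $V$ and $\Theta$, which come from commutators and from the Lie derivative. Hardy's inequality gives the first bound.

For the second, differentiate \eqref{dirac}, with $\bn_X$ in place of $\bn$, in the direction $\zeta$. The term of $\cH$ with $\Theta$ contributes nothing, since $\bC$ is phase invariant and the background scalar field vanishes where $\nabla\Theta\ne0$. We get
\[
\la\nu,\bC'J\cH''\zeta\ra=-\la\nu,\bC''(\zeta,J\cH')\ra+O\big(\|\nabla\nu\|_{L^2}(\|\bC'\zeta\|_{L^2}+\|\gamma\,\bC\|_{L^2})\big).
\]
Here $\bC=O(s^{-3})$, and $J\cH'$ equals $\cD P$ up to $O(s^{-3})$ in the momenta. Thus the variation $J\cH'$ changes $q$ by $O(s^{-1})$ and $\Xi$ by $O(s^{-1}r^{-1})$. Hardy's inequality applies again.
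\end{proof}

\subsection{Zero modes and the elliptic gauge}
Let $A$ index the $4N$ perturbations $(0,i\phi^{(j)})$ and $\chi_j\pa_{y_j^a}\Phi$, and label the first kind by $A=j0$. Let $(\zeta_A,\nu_A)$ be the corresponding variations, multiplied by constants so that $\|\psi_A\|_{L^2}\to1$ as $t\to\infty$. Translation and phase invariance give
\begin{equation}\label{zero}
\cD\zeta_A=J\cH''\zeta_A+J\bC'^*\nu_A+f_A,\qquad \bC'\zeta_A=e_A .
\end{equation}
Here $f_A$ has only momentum components, and $f_A,e_A=O(t^{-4})$ are supported in $\cK_j$. For $A=j0$ they are $O(t^{-\infty})$, and $\nu_A=0$. By \eqref{bounds},
\begin{equation}\label{zerobounds}
\|\zeta_A\|+\|\zeta_A\|_-+\|\nu_A\|_{L^2}\lesssim1,\qquad \|\cD\zeta_A\|_-+\|f_A\|_-\lesssim t^{-1}.
\end{equation}
Up to a constant, $\Lambda_j(\zeta)=\Omega(\zeta_{j0},\zeta)$ is the variation of the charge $\int\Re(\bar p\,i\phi)$ of the $j$th star. This charge is invariant under spatial translations and phase rotations, and it is conserved up to $O(t^{-\infty})$. Hence $\Lambda_j(\zeta_A)=O(t^{-\infty})$ for all $A$.

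Our gauge and orthogonality conditions are $\cG\zeta=0$, where
\[
\cG\zeta=\Big(\pa_k\big(\gamma_{ik}-\tfrac13\delta_{ik}\gamma_{ll}\big),\ \varpi^{ll},\ \Re\int\bar\psi_A\psi\,dx\Big)\in\dot H^{-1}\times\R^{4N}.
\]
Both $\cG\zeta$ and $(\pa_t\cG)\zeta$ are bounded by $\|\zeta\|_-$.

\begin{lemma}\label{gauge}
The map $(\nu,\lambda)\mapsto\cG(J\bC'^*\nu+\lambda^A\zeta_A)$ is an isomorphism from $\dot H^1\times\R^{4N}$ to $\dot H^{-1}\times\R^{4N}$, with inverse bounded independently of $t$. The same holds if $J\bC'^*\nu$ is replaced by the variation of $P$ induced by $\mathcal L_\xi\Phi$, where $\xi$ has normal and tangential parts $\nu$.
\end{lemma}

\begin{proof}
By \eqref{small} and Hardy's inequality, the block from $\nu$ to $\dot H^{-1}$ is within $o(1)$ of the invertible operator
\begin{equation}\label{flatgauge}
\nu\mapsto\big(\Delta\nu^i+\tfrac13\pa_i\pa_k\nu^k,\ -2\Delta\nu^0\big),
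\end{equation}
and the block from $\nu$ to $\R^{4N}$ is $o(1)$. The block from $\lambda$ to $\R^{4N}$ tends to the identity. The last block is bounded by a uniform constant, because $\|\pa h_j\|_{L^2}+\||y|\pa^2h_j\|_{L^2}=O(\ve_j^{3/2})$ while $\|\pa_{y^a}\phi_j\|_{L^2}\sim\ve_j^{3/2}$. So the map is a small perturbation of an invertible triangular one. In the second case the components seen by $\cG$ change by $O(s^{-3})\xi$, which is again $o(1)$ in operator norm.
\end{proof}

\subsection{Coercivity}

\begin{lemma}\label{coercive}
If $\cG\zeta=0$, then
\[
E(\zeta)\ge c\|\zeta\|^2-C\Big(\|\bC'\zeta\|_{\dot H^{-1}}^2+\|\gamma/s\|_{L^2}^2+\sum_j|\Lambda_j(\zeta)|^2\Big).
\]
\end{lemma}

\begin{proof}
We expand $E(\zeta)+\la\bC'\zeta,\nu\ra$, the quadratic part of $\cH$ in all the variables, and write $\bz=(\gamma,\varpi,\nu)$.

\emph{The scalar terms.} Take $\sum_{j=0}^N\iota_j(x/t)^2=1$, where for $j\ge1$ the function $\iota_j$ equals $1$ on $\operatorname{supp}\phi^{(j)}$ and is supported in $\{\chi_j=1\}$. The part of $E$ quadratic in $(\psi,\fp)$ is the sum of its values $E_j$ on $\iota_j(\psi,\fp)$, up to $O(t^{-1})\|\zeta\|^2$. Since $\sup(|V|^2+\Theta^2)<1$ and $g-\eta=O(1/t)$ on $\operatorname{supp}\iota_0$, the term $E_0$ controls the norm of $\iota_0(\psi,\fp)$.

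For $j\ge1$ we may replace the background by the exact star, at a cost $O(t^{-1+\delta})\|\zeta\|^2$. We use $y=\hat y_j$ as affine coordinates on the slice. Let $\dot\psi$ be the velocity that corresponds to the momentum $\fp$, and put
\[
(\varphi_j,\dot\varphi_j)=e^{-i\omega_j\tau_j(\bx_j)}\iota_j\,\big(\psi,\ \dot\psi+v_j\cdot\nabla\psi-i\Theta\psi\big).
\]
Then $E_j$ is the energy of the envelope in the coordinates $(t,y)$. As $g^{\tau a}=0$,
\[
\begin{split}
E_j&=\int\Big(-g^{tt}|\dot\varphi_j|^2+g^{ab}\pa_a\varphi_j\overline{\pa_b\varphi_j}+(1+\omega_j^2g^{\tau\tau})|\varphi_j|^2\Big)\sqrt{|g|}\,dx\\
&=\int|\dot\varphi_j|^2+|\nabla_y\varphi_j|^2+\ve_j^2\big(1-U_Q(\ve_jy)\big)|\varphi_j|^2\,dx+o(1)n_j^2,
\end{split}
\]
where $n_j^2=\int|\dot\varphi_j|^2+|\nabla_y\varphi_j|^2+\ve_j^2|\varphi_j|^2dx$. Put
\[
n^2=\|\nabla\gamma\|_{L^2}^2+\|\varpi\|_{L^2}^2+E_0+\sum_{j\ge1}n_j^2 .
\]
For fixed data $n\sim\|\zeta\|$, so errors of size $t^{-1/2}\|\zeta\|^2$ are $o(1)n^2$.

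\emph{The remaining terms.} The derivative of the matter Hamiltonian with respect to $g_{\alpha\beta}$ is $-\sqrt{|g|}\,T^{\alpha\beta}$. The variation of $T^{\alpha\beta}$ in the direction $(\psi,\fp)$ is
\[
\sum_j\sigma_ju_j^\alpha u_j^\beta,\qquad \sigma_j=2\ve_j^2Q(\ve_jy)\Re\varphi_j,
\]
up to terms bounded by $\ve_j^2\la\ve_jy\ra^{-10}(C|\dot\varphi_j|+C|\nabla_y\varphi_j|+o(1)|\varphi_j|)$ with $C$ uniform. By Hardy's inequality these terms are $o(1)n_j$ in $\dot H^{-1}$, and $\|\sigma_j\|_{\dot H^{-1}}\le Cn_j$ with $C$ uniform. Let $h[\bz]$ be the variation of the flat metric given by $(\gamma,\nu)$, and let $\ell=\sum_j\ell_j$ with $\ell_j(\bz)=\int\sigma_jh[\bz](u_j,u_j)\,dx$. Using \eqref{small} for the terms quadratic in $\bz$, we obtain
\begin{equation}\label{expand}
\begin{split}
E(\zeta)&=\tfrac12\mathcal B(\gamma,\varpi,0)-\ell(\gamma,\varpi,0)+\sum_{j\ge0}E_j+o(1)n^2+O(n\|\gamma/s\|_{L^2}),\\
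\la\bC'\zeta,\nu\ra&=\la\bC'_\eta(\gamma,\varpi),\nu\ra-\ell(0,0,\nu)+o(1)\,n\|\nabla\nu\|_{L^2}.
\end{split}
\end{equation}
Here $\bC'_\eta(\gamma,\varpi)=(\Delta\gamma_{ll}-\pa_i\pa_k\gamma_{ik},-2\pa_k\varpi^{ik})$, and $\mathcal B$ is the flat quadratic form
\begin{multline*}
\tfrac12\mathcal B(\bz)=\int|\varpi|^2-\tfrac12(\varpi^{ll})^2+\varpi^{ik}V\cdot\nabla\gamma_{ik}+\tfrac14|\nabla\gamma|^2-\tfrac12|\operatorname{div}\gamma|^2\\
+\tfrac12\operatorname{div}\gamma\cdot\nabla\gamma_{ll}-\tfrac14|\nabla\gamma_{ll}|^2\,dx+\la\bC'_\eta(\gamma,\varpi),\nu\ra .
\end{multline*}

\emph{Completing the square.} The tensor $(\eta+2d\tau_j\otimes d\tau_j)(-\Delta_y)^{-1}\sigma_j$, extended to be independent of $\tau_j$, solves the flat linearized Einstein equations with source $\sigma_ju_j\otimes u_j$. Inverting \eqref{flatgauge}, we make it satisfy the first two conditions of $\cG$ by a gauge transformation independent of $\tau_j$. This does not change its $(u_j,u_j)$ component. Call the result $\bz_j$. Then
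\[
\ell_j(\bz_j)=\int\sigma_j(-\Delta_y)^{-1}\sigma_j\,dx .
\]
Since the solution is stationary, $\mathcal B(\bz_j,\cdot\,)=\ell_j$ when $V$ is replaced by $v_j$.

The functions $\nabla\gamma_j$, $\varpi_j$, $\nabla\nu_j$ are obtained from $\sigma_j$ by Fourier multipliers that are homogeneous of degree $-1$ and smooth off the origin. Their $L^2$ norms are therefore at most $Cn_j$, with $C$ uniform. Their norms on $\{|\hat y_j|\gtrsim t\}$ are $O(t^{-1/2})\|\zeta\|$. So, up to $o(1)$ errors, $\bz_*=\sum_j\bz_j$ satisfies $\mathcal B(\bz_*,\cdot\,)=\ell$, and the cross terms $\ell_j(\bz_k)$ with $j\neq k$ vanish. Now add the two lines of \eqref{expand} with $\nu=\nu_*$. With $\mathbf d=(\gamma-\gamma_*,\varpi-\varpi_*,0)$, this gives
\begin{equation}\label{square}
E(\zeta)=\tfrac12\mathcal B(\mathbf d)+E_0+\sum_{j\ge1}\big(E_j-\tfrac12\ell_j(\bz_j)\big)+o(1)n^2+O\big(n\|\gamma/s\|_{L^2}+n\|\bC'\zeta\|_{\dot H^{-1}}\big).
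\end{equation}

Under the gauge conditions, $\bC'_\eta=(\frac23\Delta\gamma_{ll},-2\operatorname{div}\varpi)$. By \eqref{expand}, $\bC'_\eta\mathbf d=\bC'\zeta+o(1)n$ in $\dot H^{-1}$. Up to an error of this size, both components of $\mathbf d$ are therefore traceless and divergence free. On such pairs
\[
\tfrac12\mathcal B\ge\big(1-\max_j|v_j|\big)\int|\varpi|^2+\tfrac14|\nabla\gamma|^2dx .
\]

After the rescaling $Y=\ve_jy$, the expression $E_j-\frac12\ell_j(\bz_j)$ is $\int|\dot\varphi_j|^2$ plus the form in \eqref{coerc0}, up to $o(1)n_j^2$. The last condition in $\cG$ makes the projections on $iQ$ and $\nabla Q$ of relative size $o(1)$. The variation of the charge equals $2u_j^0\int\sigma_jdx+o(1)\ve_j^{-1/2}n$, and $\ve_j^{1/2}\int\sigma_jdx$ is the projection on $Q$ in the normalization of $n_j$. So this projection is bounded by $C|\Lambda_j(\zeta)|+o(1)n$. Hence
\[
E_j-\tfrac12\ell_j(\bz_j)\ge cn_j^2-o(1)n^2-C|\Lambda_j(\zeta)|^2
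\]
with $c$ uniform. The positive terms in \eqref{square} thus control $n^2$ with a uniform constant, and they absorb $o(1)n^2$.
\end{proof}

\subsection{Energy estimates}
We now prove Proposition \ref{linear}. Normalize the sum on its right side to $1$. Until Gr\"onwall's inequality is applied, constants are independent of $M$ unless written $C_M$.

\subsubsection{Change of gauge}
Linearize \eqref{bianchi} and apply Lemma \ref{scalar} with $m=2M$ to the variation $\delta W$ in the direction $w$. This gives $\|s^{2M-2}\pa^{\le1}\delta W(t)\|_{L^2}\le C_M$.

By Lemma \ref{gauge} there are a unique vector field $\xi$ and unique functions $\lambda^A(t)$ with the following property. If $(\zeta',\nu')$ are the variations at $\Phi$ given by
\[
w'=w-\mathcal L_\xi\Phi,
\]
then $\cG(\zeta'-\lambda^A\zeta_A)=0$. Both $\xi$ and $\lambda$ vanish for large $t$. By elliptic regularity $\nabla\xi$ is smooth in $t$ with values in $H^\infty$, which justifies the computations below. The defining equation and its time derivative give the crude bound $\|\nabla\xi\|_{L^2}+\|\nabla\pa_t\xi\|_{L^2}\le C_M$. Since $\cE(\Phi)=O(s^{-\infty})$, it follows from \eqref{gaugevar} that
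\begin{equation}\label{R}
\|s\,D\cE(\Phi)w'(t)\|_{L^2}\le\cR(t):=C_Mt^{3-2M}.
\end{equation}
Put $\nu=\nu'-\lambda^A\nu_A$ and $\gamma=\gamma'-\lambda^A\gamma_A$.

\subsubsection{The phase of the wave}
The linearized equations at $\Phi$ and at $\Phi^\circ$ differ by terms supported in $\cK_0$. In the constraints and in the equation for $\varpi$, these terms are
\begin{equation}\label{feedback}
O(t^{-3/2})(|\psi'|+|\nabla\psi'|+|\fp'|)+O(t^{-3})(|\gamma|+|\nu|).
\end{equation}
In the equations for $(\psi,\fp)$ there is a source $\mathcal S(\gamma,\nu)$, whose norm in $H^1\times L^2$ is at most $Ct^{-3/2}\|(\gamma,\nu)\|_{H^1(\cK_0)}$. Let $\flat$ denote spatial mollification at scale $t^{1/2}$, with a compactly supported kernel. Then $\|f-f^\flat\|_{H^1}\lesssim t^{1/2}\|\nabla f\|_{L^2}$. So replacing $(\gamma,\nu)$ by $(\gamma^\flat,\nu^\flat)$ in $\mathcal S$ costs $Ct^{-1}\|\nabla(\gamma,\nu)\|_{L^2}$.

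Write $\rho_\alpha=\pa_\alpha\rho$, $\mathsf a=\nu^{\flat\alpha}\rho_\alpha$, $\mathsf b=\gamma^\flat_{ik}\rho_i\rho_k/2\rho_0$ and $\mathsf c=\rho_0\gamma^\flat_{ll}/2$. Since $\pa_\alpha\phi_\pm=\pm i\rho_\alpha\phi_\pm+O(t^{-5/2+\delta})$, the leading part of $\mathcal S(\gamma^\flat,\nu^\flat)$ is
\begin{equation}\label{lead}
\sum_\pm\big(\pm i(\mathsf a-\mathsf c)\phi_\pm,\ -2\rho_0(\mathsf a+\mathsf c-2\mathsf b)\phi_\pm\big).
\end{equation}
Let $\chi_0(x/t)$ equal $1$ near $\cK_0$ and be supported inside the light cone. Let $\vartheta$ vanish for large $t$ and solve
\[
\Big(\pa_t+\frac xt\cdot\nabla\Big)\vartheta=\chi_0(\mathsf a-\mathsf b).
\]
Put $\mu=\mathsf c-\mathsf b-\frac xt\cdot\nabla\vartheta$, and let $p_\pm$ be the momentum of $\phi_\pm$ in the metric $g$. Define the purely scalar variation
\[
\zeta_\vartheta:\qquad(\psi,\fp)=\sum_\pm\pm i\big(\vartheta\phi_\pm,\ \vartheta p_\pm+2\mu\phi_\pm\big).
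\]
Insert it in the Klein-Gordon equation of $g$. The leading terms are $\pm i(\pa_t\vartheta-\mu)\phi_\pm$ and $-2\rho_0(\pa_t\vartheta+\mu+2\frac xt\cdot\nabla\vartheta)\phi_\pm$, and these equal \eqref{lead}. As $(\Box_g-1)\phi_\pm=O(t^{-7/2+\delta})$, the variation $\zeta_\vartheta$ solves the equation with source $\mathcal S(\gamma^\flat,\nu^\flat)$ up to a remainder. This remainder, and the gradient of its first component, are bounded on $\cK_0$ by
\begin{equation}\label{rem}
t^{-3/2}\big(|\nabla^2\vartheta|+|\nabla(\gamma^\flat,\nu^\flat)|+|\pa_t\gamma^\flat|\big)+t^{-5/2+\delta}\big(|\nabla\vartheta|+|(\gamma^\flat,\nu^\flat)|\big)+t^{-7/2+\delta}|\vartheta| .
\end{equation}
Note that $\pa_t\nu$ does not occur.

\subsubsection{The system}
Put $\zeta=\zeta'-\lambda^A\zeta_A-\zeta_\vartheta$, so that $\cG\zeta=0$. Define
\[
\cA^2=\|\gamma/s\|_{L^2}^2+t^{-2}|\lambda|^2+\sum_j|\Lambda_j(\zeta)|^2+t^{-4}\|\vartheta\|_{L^2}^2+t^{-2}\|\nabla\vartheta\|_{L^2}^2+t^{-1}\|\nabla^2\vartheta\|_{L^2}^2,
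\]
\[
\cN=\|\zeta\|+\cA,\qquad \cN_1=\cN+\|\nabla\nu\|_{L^2}+|\dot\lambda| .
\]
We have
\begin{equation}\label{system}
\cD\zeta=J\cH''\zeta+J\bC'^*\nu-\dot\lambda^A\zeta_A+f,\qquad \bC'\zeta=e,
\end{equation}
where $f$ has no $\gamma$ component. In particular $\|\pa_t\gamma\|_{L^2}+\|\pa_t\gamma^\flat\|_{L^2}\lesssim\cN_1$. The errors come from \eqref{R}, from $\lambda^A(f_A,e_A)$, from \eqref{feedback}, from the mollification, and from \eqref{rem}. We use that $\|\zeta_\vartheta\|\lesssim t^{1/2}\cA$, and that $\|F\|_{\dot H^{-1}}\lesssim\|sF\|_{L^2}$. This gives
\begin{equation}\label{errors}
\|f\|+\|e\|_{L^2}\lesssim t^{-1}\cN_1+\cR,\qquad \|f\|_-+\|e\|_{\dot H^{-1}}\lesssim\cA+t^{-1/2}\cN_1+\cR .
\end{equation}
Now apply $\cG$ to \eqref{system} and use $\cG\pa_t\zeta=-(\pa_t\cG)\zeta$. Lemma \ref{gauge} and \eqref{bounded} show that
\begin{equation}\label{N1}
\cN_1\lesssim\cN+\cR .
\end{equation}

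We claim that
\begin{equation}\label{deriv}
\Big|\frac d{dt}E(\zeta)\Big|+\Big|\frac d{dt}\cA^2\Big|\lesssim t^{-1}\cN^2+t\cR^2 .
\end{equation}
For $E$, insert \eqref{system} in Lemma \ref{identities}. The first term drops out because $J$ is antisymmetric. The second is bounded by that lemma, and the last by \eqref{errors}. For the third, \eqref{zero} and \eqref{zerobounds} give
\[
\la\cH''\zeta,\zeta_A\ra=\Omega(\cD\zeta_A-f_A,\zeta)-\la e,\nu_A\ra=O\big(t^{-1}\|\zeta\|+\|e\|_{L^2}\big).
\]
In $\cA^2$, the first two terms are handled by \eqref{N1}. The flow of $\cD$ preserves $\Omega$, so \eqref{zero} and \eqref{system} give
\[
\frac d{dt}\Lambda_j(\zeta)=\Omega(\zeta_{j0},f)+O(t^{-\infty})\cN_1 .
\]
For the last three terms we use the transport equation for $\vartheta$. The $L^2$ norms of its right side, and of the first and second derivatives of its right side, are bounded by $t\cN_1$, $\cN_1$ and $t^{-1/2}\cN_1$. This proves \eqref{deriv}.

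By Lemma \ref{coercive}, \eqref{errors} and \eqref{N1}, the quantity $\mathcal F=E(\zeta)+C_*(\cA^2+\cR^2)$ is comparable to $\cN^2+\cR^2$ when $C_*$ is large. It satisfies $-\dot{\mathcal F}\le Ct^{-1}\mathcal F+C_Mt^{7-4M}$ with $C$ independent of $M$, and it equals $C_*\cR^2$ for large $t$. For large $M$, Gr\"onwall's inequality from infinity gives $\cN_1\le C_Mt^{4-2M}$. Hence, by Hardy's inequality,
\begin{equation}\label{wprime}
\|w'(t)\|_{L^2(|x|\le2t)}\le C_Mt^{5-2M}.
\end{equation}

\subsubsection{Return to wave coordinates}
Let $\bar h'$ be the trace reversal of the metric part of $w'$. By \eqref{gaugevar},
\[
\Box_g\xi^\mu=\delta W^\mu-|g|^{-1/2}\pa_\alpha\big(|g|^{1/2}\bar h'^{\alpha\mu}\big)+O(s^{-\infty})(|\xi|+|w'|).
\]
Integrate this over $t\ge t_1$ against the solution of $\Box_gF=0$ with data $(0,F_1)$ at $t_1$, where $F_1$ is supported in $|x|\le2t_1$. This solution stays supported in $|x|\le2t$. We move the derivative from $\bar h'$ to $F$, and use \eqref{wprime} and Lemma \ref{scalar}. By duality,
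\[
\|\xi(t_1)\|_{L^2(|x|\le2t_1)}\le C_Mt_1^{6-2M}.
\]

Write $\chi=\chi(|x|/t)$. In the identity
\[
\|\chi w\|_{0,m}^2=\iint s^{2m}\chi^2\,w\cdot(w'+\mathcal L_\xi\Phi),
\]
integrate the derivatives of $\xi$ by parts. Since $\|\pa^{\le1}w(t)\|_{L^2}\le C_Mt^{-M}$, the result, including the boundary term at $t_0$, is bounded when $m=\frac32M-4$. Interpolating with $\|w\|_{2,M}$ gives $\|\chi w\|_{1,5M/4-2}\le C_M$.

For $|x|\ge t$ we have $\phi=0$, and so
\[
D\cP(\Phi)w=\big(\Box_gh+O(s^{-2})\pa h+O(s^{-3})h,\ (\Box_g-1)\psi\big)
\]
there. For $|x|\le t$ the additional terms are $O(|\pa^{\le1}w|)$, which we have just estimated. Lemma \ref{scalar} now gives $\|w\|_{0,5M/4-4}\le C_M$ if $T$ is large. For $M\ge32$ this proves Proposition \ref{linear}.

\section{Scattering from infinity}

\subsection{The system}
As in \cite{LS,CL}, we cut off the error and solve backward. For large $R$, let $w=w_R=(h,\psi)$ solve
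\begin{equation}\label{wR}
\cP(\Phi+w)-\cP(\Phi)=F_R:=-\chi(s/R)\cP(\Phi),\qquad w=0\ \text{ for }t\ge2R .
\end{equation}
This is a quasilinear wave system for the metric $\hat g=g+h$. The solution continues backward as long as it stays small in $C^2$, and it vanishes for $s\ge2R$. Every norm $\|F_R\|_{k,m}$ is bounded independently of $R$.

Fix $k\ge8$, then $M\ge16(k+1)$ large, and then $T$ large. We make the bootstrap assumption
\begin{equation}\label{boot}
\|w\|_{k+1,M}\le1\quad\text{on }\{t\ge t_0\}.
\end{equation}
It implies $|\pa^{\le k-2}w|\le C_{k,M}s^{-M}\le s^{-3}$.

\subsection{The top order estimate}

\begin{lemma}\label{top}
Under \eqref{boot}, we have $\|w\|_{k+1,m}\le C_{k,m}(\|w\|_{k,m+1}+\|F_R\|_{k,m+1})$ for all $m\ge m(k)$. The threshold $\ve_0$ does not depend on $k$.
\end{lemma}

\begin{proof}
The coefficients of the first order terms in \eqref{wR} are bounded by an absolute constant times $|\pa g|+|\pa\phi|+|\pa w|$. Since $X\hat g$ and $\pa V$ are $O(1/s)$, it follows from \eqref{small} that $f=X^kw$ satisfies
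\begin{equation}\label{commuted}
|\Box_{\hat g}f|\le o(1)\bw|\pa f|+C_ks^{-1}|\pa^{k+1}w|+C_k|\pa^{\le k}w|+C_k|\pa^{\le k}F_R|,
\end{equation}
where $o(1)$ is independent of $k$.

We absorb the first term with a local energy multiplier, as in \cite{MS}. Let $\mathbf m(Y)=Y/(1+\la Y\ra)$, so that $\nabla\mathbf m\ge\frac12\la Y\ra^{-2}$. Put $\mathbf m_j=\mathbf m(\ve_j\hat y_j)$ and
\[
X_1=X-\kappa_1\sum_j\chi_j\mathbf m_j\cdot\pa_{y_j},\qquad \mathsf q=-\kappa_1\sum_j\chi_j\big(\tfrac12\operatorname{div}_{y_j}\mathbf m_j-\tfrac14\bw_j\big).
\]
We choose a uniform $\kappa_1>0$ so that $X_1$ is uniformly timelike. Consider the current $T_{\alpha\beta}[f]X_1^\beta+\mathsf qf\pa_\alpha f$, where $T[f]$ is the massless stress tensor, summed over the real components of $f$. In the flat metric, the $j$th star contributes to its divergence
\[
-\kappa_1\chi_j\big(\pa_a\mathbf m_j^b\,\pa_af\pa_bf-\tfrac14\bw_j\,\pa^\alpha f\pa_\alpha f\big)\le-\tfrac14\kappa_1\chi_j\bw_j\big(|\pa_\tau f|^2+|\nabla_yf|^2\big).
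\]
By \eqref{small}, all other terms quadratic in $\pa f$ are bounded by $(o(1)\bw+C/s)|\pa f|^2$. Multiply the current by $s^{2m+1}$ and integrate. The boundary term has a good sign up to $\int s^{2m+1}|f|^2dx$, which we write as a spacetime integral. For large $m$ we get
\[
\iint s^{2m+1}\Big(\bw+\frac ms\Big)|\pa f|^2\le\iint s^{2m+1}\big(C_0|\Box_{\hat g}f|+C_m|f|\big)\big(|\pa f|+|f|\big),
\]
with $C_0$ uniform. Together with \eqref{commuted}, this gives
\[
m\|\pa X^kw\|_{0,m}^2\le C_k\|w\|_{k+1,m}^2+C_{k,m}\big(\|w\|_{k,m+1}+\|F_R\|_{k,m+1}\big)^2 .
\]

Modulo $\pa X$ and first order terms, $\hat g^{\alpha\beta}\pa_\alpha\pa_\beta$ is a spatial operator close to $\Delta-V^iV^k\pa_i\pa_k$, which is elliptic. Applying elliptic estimates successively to $X^{k-1}w,\dots,w$ gives
\[
\|w\|_{k+1,m}\le C_k\|\pa X^kw\|_{0,m}+C_{k,m}\big(\|w\|_{k,m}+\|F_R\|_{k,m}\big).
\]
The lemma follows when $m$ is large compared with $C_k$.
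\end{proof}

\subsection{Improving the bootstrap assumption}
The difference $D\cP(\Phi)w-F_R$ is quadratic in $w$ and its first two derivatives. So \eqref{boot} gives $\|D\cP(\Phi)w\|_{1,2M}\le C$, where $C$ now depends on $k$ and $M$. Proposition \ref{linear} then gives $\|w\|_{0,9M/8}\le C$. Interpolating with \eqref{boot}, and using $M\ge16(k+1)$, we get $\|w\|_{k,M+2}\le C$. Lemma \ref{top} yields $\|w\|_{k+1,M+1}\le C$. Therefore
\[
\|w\|_{k+1,M}\le C/T\le\tfrac12
\]
if $T\ge T(k,M)$. By continuity in $t_0$, the solution $w_R$ exists and satisfies \eqref{boot} on $\{t\ge T(k,M)\}$, for every $R$.

\subsection{Taking the limit}
Fix one admissible pair $(k,M)$ and put $T=T(k,M)$. For any larger admissible pair $(k',M')$, the same functions $w_R$ satisfy \eqref{boot} for $t\ge T(k',M')$. On the remaining bounded time interval, the standard energy estimates propagate the regularity and the weights, uniformly in $R$. Hence a subsequence converges in $C^\infty_{\rm loc}$ to a function $w$ that is $O(s^{-\infty})$ with all derivatives, and $\cP(\Phi+w)=0$.

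The gauge vector $W$ of $\Phi+w$ is $O(s^{-\infty})$, and by \eqref{bianchi} it satisfies $\Box_{\hat g}W=O(s^{-\infty})\pa W$. Lemma \ref{scalar} holds for $\hat g$ and, by a cutoff, for rapidly decreasing functions. It gives $W=0$ for large $t$, and uniqueness gives $W=0$ for all $t\ge T$. Thus $\Phi+w$ solves \eqref{EKG} in wave coordinates. It inherits \eqref{asymp}, \eqref{norad} and \eqref{small} from $\Phi$. Since $\hat g$ is uniformly close to $\eta$, the level sets of $t$ are Cauchy hypersurfaces.

\subsection{Geodesic completeness}
Parametrize a future inextendible causal geodesic by $t$, which ranges up to $\infty$. Let $v=dx/dt$, and let $\dot t$ be the derivative of $t$ with respect to an affine parameter. It suffices to bound $\dot t$. The geodesic equation gives
\[
\Big|\frac{dv}{dt}\Big|+\Big|\frac d{dt}\ln\dot t\Big|\le C|\pa\hat g|\le o(1)\bw+Cs^{-2}.
\]
Let $3d=1-\max_j|v_j|$. If $|v|\le1-d$ at all times, then $\dot t^2$ is bounded by a multiple of the conserved squared length of the tangent vector.

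Otherwise $|v(t_1)|>1-d$ for some $t_1$. As long as $|v-v(t_1)|\le d$, the displacement from each star in the direction of $v(t_1)$ increases at a rate of at least $d/2$. So $\int\bw\,dt$ is bounded by a uniform constant, and $v$ and $\ln\dot t$ change by $o(1)$. The condition $|v-v(t_1)|\le d$ therefore persists, and $\dot t$ is bounded. This completes the proof of Theorem \ref{main}.

\end{document}
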